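# Morse–Smale isotopy classes and minimal entropy on 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A diffeomorphism of a closed orientable 3-manifold is isotopic to a Morse–Smale diffeomorphism if and only if its action on the fundamental group has subexponential growth. This settles, for these manifolds, a problem of Smale and of Shub and Sullivan. We also determine the asymptotic minimal entropy of the powers of every mapping class. When the forward and backward growth rates differ, we construct exact entropy minimizers for all large powers. The main tool is a two-sided tightening argument for sphere systems.

## 1. Introduction

Smale [Sm] asked which classes of maps contain a Morse–Smale diffeomorphism. Shub and Sullivan [Sh, SS] studied this for isotopy classes, and asked more generally for representatives of least topological entropy $h$. The second question is restated in [FL, Question 1.4].

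**Previous results.**

- For surfaces, the Morse–Smale classes were determined by da Rocha [dR], and the least entropy is given by Nielsen–Thurston theory [FLP].
- In dimension at least six, the Morse–Smale problem was reduced to algebra by Shub–Sullivan [SS], Franks–Shub [FS] and Maller [Ma].
- For simply connected manifolds of dimension at least six, Wang and Wilkinson [WW1] recently showed that the homological entropy bound is asymptotically sharp for powers. They also determined when a power attains it by a fitted diffeomorphism. Minimizers in certain four-dimensional classes are constructed in [FL, WW2].
- In dimension three the Whitney trick used in high dimensions is unavailable. Morse–Smale diffeomorphisms are classified up to conjugacy [BGP], but this does not say which isotopy classes occur. Fried [Fr] found fitted minimizers for some automorphisms of $T^3$. On connected sums of copies of $S^1\times S^2$, Carvalho and Oertel [CO] realized train track maps in one handlebody of a Heegaard splitting. This controls the 1-handles but not the 2-handles, and the entropy depends on both.

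I know of no previous solution of either problem for general 3-manifolds.

**Results.** Throughout, $M$ is a closed connected orientable 3-manifold, $\pi=\pi_1M$, and $f$ is a diffeomorphism of $M$, possibly reversing orientation. Let $\Phi\in\operatorname{Aut}\pi$ represent its action. For a finite generating set put
$$\gamma_\pm(f)=\lim_{n\to\infty}\frac1n\log\max\bigl(1,\max_s|\Phi^{\pm n}(s)|\bigr),$$
where $s$ runs over the generators and $|\cdot|$ is word length. These numbers depend only on the outer class of $\Phi$. Put $\Gamma(f)=\max(\gamma_+(f),\gamma_-(f))$.

Bowen [Bo] proved that every continuous map homotopic to $f$ has entropy at least $\gamma_+(f)$. Hence every homeomorphism homotopic to $f$ has entropy at least $\Gamma(f)$.

**Theorem A.** *The following are equivalent.*

1. *$f$ is isotopic to a Morse–Smale diffeomorphism.*
2. *$f$ is homotopic to continuous maps of arbitrarily small entropy.*
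3. *$\gamma_+(f)=0$.*

In particular, if a positive power of $f$ is isotopic to a Morse–Smale diffeomorphism, then so is $f$. In high dimensions there is an obstruction to this [FS].

A *Smale diffeomorphism* is a structurally stable diffeomorphism with zero-dimensional nonwandering set. Let $h_{\inf}(f)$ be the infimum of entropy over the isotopy class of $f$.

**Theorem B.**

1. *For every $f$ we have $\lim_{n\to\infty} h_{\inf}(f^n)/n=\Gamma(f)$.*
2. *If $\gamma_+(f)\ne\gamma_-(f)$, then for all large $n$ the map $f^n$ is isotopic to a Smale diffeomorphism of entropy exactly $n\Gamma(f)$. It minimizes entropy among all homeomorphisms in its homotopy class.*

**Theorem C.** *Let $M=\#_r\,S^1\times S^2$. Suppose that $\Phi$ and $\Phi^{-1}$ are represented on the same marked graph by maps whose transition matrices have spectral radii $\lambda$ and $\mu$. Then $f$ is isotopic to a Smale diffeomorphism of entropy at most $\log\max(\lambda,\mu)$.*

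For example, $a\mapsto b,\ b\mapsto c,\ c\mapsto ab$ and its inverse $a\mapsto ca^{-1},\ b\mapsto a,\ c\mapsto b$ are both train track maps on the rose. Their growth rates are the real roots $1.32\ldots$ of $x^3-x-1$ and $1.46\ldots$ of $x^3-x^2-1$. The corresponding classes therefore have least entropy $\log 1.46\ldots$, and it is attained.

Theorem A is a complete answer for closed orientable 3-manifolds. Theorem B is a partial answer to the entropy question: I do not determine $h_{\inf}(f)$ itself in general, or prove attainment when $\gamma_+=\gamma_->0$.

**Method.** Carvalho [Ca] lowers the growth rate of a handlebody automorphism in four steps. He enlarges a disc system until it contains a tighter competitor, shows that the enlargement is finite, moves the old object onto the competitor, and compares block incidence matrices.

Our argument has a similar outline, for a spine and its dual spine at once. What we enlarge is the intersection pattern of two sphere systems, until it carries tight competitors for both (Proposition 4). The enlargement uses Guirardel's quadrants [Gu]. Iezzi [Ie] built pairs of sphere systems from Guirardel cores for free groups. Lemma 2 is a form of the light bulb trick. The irreducible case, in §6, is mostly an assembly of classical results. Geometrization is used throughout.

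## 2. Intersection matrices

By a *flow* on a closed 3-manifold, possibly disconnected, we mean a downward gradient-like flow of a Morse function with two properties. It is radial near its sinks and sources, and each nonconstant orbit ends at a critical point of smaller index than the one where it starts. The function can then be rearranged to be self-indexing.

The *spine* $A$ is the union of the unstable manifolds $W^u(p)$ with $\operatorname{ind}p\le1$. The *dual spine* $R$ is the union of the stable manifolds $W^s(p)$ with $\operatorname{ind}p\ge2$. Both are finite graphs.

A diffeomorphism $F$ is *admissible* if $F(W^u(p))$ is transverse to $W^s(q)$ whenever $\operatorname{ind}p\le\operatorname{ind}q$. Admissible maps are dense. For such $F$ the following matrices have finite entries:
$$G_1(F)_{pq}=\#\bigl(F(W^u(p))\cap W^s(q)\bigr)\qquad(\operatorname{ind}p=\operatorname{ind}q=1),$$
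$$G_2(F)_{pq}=\#\bigl(F^{-1}(W^s(p))\cap W^u(q)\bigr)\qquad(\operatorname{ind}p=\operatorname{ind}q=2).$$
They depend only on $F|_A$ and $F^{-1}|_R$. Writing $\rho$ for spectral radius, put
$$c(F)=\log\max\bigl(1,\rho(G_1(F)),\rho(G_2(F))\bigr).$$
A diffeomorphism has *complexity at most $c$* if it is isotopic to an $F$ that is admissible for some flow and has $c(F)\le c$. Reversing the flow shows that its inverse then has the same property.

**Theorem 1 (Shub–Sullivan).** *An admissible $F$ is isotopic to a Smale diffeomorphism of entropy $c(F)$. If $c(F)=0$, that diffeomorphism is Morse–Smale.*

This is the fitting theorem [SS, Theorem 1.1 and Proposition 1.1], which has no dimension restriction; see also [WW2, §3.1]. It applies to a diffeomorphism that sends each stage of a handle filtration into its interior, with images of cores transverse to cocores. It gives an isotopic Smale diffeomorphism whose nonwandering dynamics is given by the geometric intersection matrices.

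To reach that setting, replace $F$ by $\xi_tF\xi_t$, where $\xi_t$ is the flow and $t$ is large. This does not change $G_1$ or $G_2$. The matrices in indices 0 and 3 have spectral radius 1. When the entropy is zero, every basic set is a periodic orbit.

## 3. Tightening two sphere systems at once

In §§3–5 we assume that $M$ is oriented and not irreducible. The case $M=S^1\times S^2$ is included.

### Trees and models

A finite system of disjoint spheres in $M$ is *complete* if cutting along it and capping with balls gives irreducible manifolds. Fix one, and let $P$ be the disjoint union of the capped components other than $S^3$. It may be empty. The same operation in the universal cover $\tilde M$ gives an oriented manifold $\tilde P$ with a free $\pi$-action and quotient $P$.

The oriented $\pi$-manifold $\tilde P$ does not depend on the system. Indeed, innermost-disc surgery joins any two complete systems by a sequence of complete systems, each obtained from the last by adding or deleting a sphere. (This is the proof of uniqueness of prime decomposition in [Ha].) An added sphere bounds a ball in the capped manifold, so it does not change $\tilde P$.

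Let $\varepsilon=\deg f$. Comparing a complete system with its image under $f$, we obtain a diffeomorphism $k:P\to P$, of degree $\varepsilon$ on every component, with a lift satisfying
$$\tilde k(ax)=\Phi(a)\tilde k(x)\qquad(a\in\pi,\ x\in\tilde P).\tag{1}$$

A *Grushko tree* is a simplicial tree with a cocompact $\pi$-action without inversions, such that edge stabilizers are trivial and the nontrivial vertex stabilizers are exactly the stabilizers of the components of $\tilde P$. A vertex is *free* if its stabilizer is trivial.

Fix a finite graph $L\subset P$ meeting every component, and let $\tilde L\subset\tilde P$ be its preimage. A *model* for a Grushko tree $T$ is an oriented 3-manifold $Q$ with a free, proper, cocompact, orientation-preserving $\pi$-action, together with the following data.

- An equivariant family of disjoint spheres $S_e$ with dual tree $T$, such that the capped complementary region $Q_v$ is $S^3$ for each free vertex $v$.
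- An equivariant orientation-preserving identification of the union of the other $Q_v$ with $\tilde P$, under which the caps miss $\tilde L$.

Thus $\tilde L\subset Q$. Every Grushko tree has a model, obtained by equivariant connected sum. The cover $\tilde M$ is a model for the tree of a complete sphere system.

A system of *dual arcs* in $Q$ is an equivariant family of embedded arcs $\alpha_e$, one for each edge $e$, with these properties.

- The arc $\alpha_e$ meets the spheres in exactly one point, transversely, on $S_e$.
- At a free vertex $v$, all incident arcs end at one point $x_v$. At a non-free vertex they end on $\tilde L$.
- Apart from their endpoints, the arcs are disjoint from each other and from $\tilde L$.

**Lemma 2 (moving onto a competitor).** *Let $Q,Q'$ be models for $T$, with dual arcs $\alpha_e,\alpha'_e$ having the same endpoints on $\tilde L$. After altering the $\alpha'_e$ arbitrarily near their endpoints, there is an equivariant orientation-preserving diffeomorphism $Q\to Q'$ that is the identity on $\tilde L$ and takes $S_e$ to $S'_e$ and $\alpha_e$ to $\alpha'_e$.*

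*Proof.* For free $v$, identify $(Q_v,x_v)$ with $(Q'_v,x'_v)$, equivariantly and preserving orientation. The two capped manifolds are now identified. Alter the $\alpha'_e$ so that their germs at the endpoints agree with those of the $\alpha_e$.

Pass to the quotient by $\pi$. Each half of a dual arc joins its endpoint to a cap, and each cap meets exactly one half-arc. Shrink each cap and pull it back along its half-arc, until the two become a short initial segment with a small ball at its end. This is an ambient isotopy fixing $L$, the endpoints, and the other half-arcs and caps. The two families can be shrunk to the same configuration, so an ambient isotopy carries one family to the other.

Lift this isotopy. It fixes the lifted endpoints, so it takes the half-arc and cap belonging to an edge of $T$ to those belonging to the same edge.

Finally, the two gluing maps for each sphere differ by an orientation-preserving diffeomorphism of $S^2$ fixing the point on the arc. This is isotopic to the identity relative to that point, so it can be corrected in a collar. ∎

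### The enlargement

Let $T_1,T_2$ be Grushko trees, and let $\pi$ act diagonally on the square complex $T_1\times T_2$.

**Lemma 3 (finite enlargement).** *Let $D$ be a connected invariant subgraph of the 1-skeleton of $T_1\times T_2$. Suppose that it has finitely many orbits of edges and projects onto both factors. Then $D$ lies in an invariant subcomplex $C$ with finitely many orbits of cells, such that every fibre of each projection $C\to T_i$ is a nonempty tree.*

*Proof.* A *half-tree* is a component of the complement of the midpoint of an edge. A *quadrant* is a product of half-trees of $T_1$ and $T_2$. Call it *light* if it contains no vertex of $D$. Let $C$ consist of the cells with no vertex in a light quadrant. Then $D\subset C$.

The fibre of $C$ over a vertex is spanned by the vertices in an intersection of half-trees, so it is a subtree. The fibre over an interior point of an edge is the intersection of the fibres over its ends. All fibres are nonempty because $D$ projects onto both factors. In particular $C$ is connected.

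For an edge $e_1$ of $T_1$, let $K(e_1)\subset T_2$ be the subtree spanned by the vertices $w$ with $e_1\times w\subset D$. It is finite, since $e_1$ has trivial stabilizer and $D$ has finitely many orbits of edges. Define $K(e_2)\subset T_1$ in the same way.

Suppose $e_1\times e_2\subset C$. Then each of the four quadrants defined by $e_1,e_2$ contains a vertex of $D$. We claim that $e_2\subset K(e_1)$ or $e_1\subset K(e_2)$. If not, all edges of $D$ over $e_1$ join the same pair of quadrants, and so do all edges over $e_2$. Every other edge stays within one quadrant. Two pairs cannot connect four quadrants, so $D$ is disconnected. This contradiction proves the claim.

Hence $C$ has finitely many orbits of squares. As edge stabilizers are trivial, the fibre over the midpoint of any edge is a finite tree. So $C$ has finitely many orbits of edges and, being connected, finitely many orbits of vertices. ∎

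**Proposition 4 (two-sided tightening).** *For $i=1,2$, let $Q_i$ be a model for $T_i$ with dual arcs $\alpha^i_e$. Let*
$$g_1:V(T_1)\to V(T_2),\qquad g_2:V(T_2)\to V(T_1)$$
*be any equivariant maps of vertex sets. There is an equivariant orientation-preserving diffeomorphism $J:Q_2\to Q_1$, the identity on $\tilde L$, with both of the following properties.*

- *For each edge $e=[v,w]$ of $T_2$, the arc $J(\alpha^2_e)$ crosses the sphere of each edge of the geodesic $[g_2v,g_2w]$ once, transversely, and meets no other sphere of $Q_1$.*
- *For each edge $e=[v,w]$ of $T_1$, the arc $J^{-1}(\alpha^1_e)$ crosses the spheres of $Q_2$ in the same way along $[g_1v,g_1w]$.*

*Proof.* We build one manifold that is a model for both trees and contains tight competitors for both systems of arcs.

*Step 1: the competitors.* Orient the edges invariantly. For an edge $e=[v,w]$ of $T_1$, consider the edge path
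$$\beta^1_e=(\{v\}\times[g_1v,g_1w])\cup(e\times\{g_1w\})$$
from $(v,g_1v)$ to $(w,g_1w)$. Define $\beta^2_e$ symmetrically. Each of the two families has connected union. Let $D$ be the union of both families and the orbit of one edge path joining them. Take $C\supset D$ from Lemma 3.

The only cells of $T_1\times T_2$ with nontrivial stabilizer are the vertices $(v,g_1v)$ with $v$ non-free. Call them *special*. They lie in $C$, correspond to the components of $\tilde P$, and are also the vertices $(g_2w,w)$ with $w$ non-free.

*Step 2: thickening $C$.* Build an oriented 4-manifold $W$ as follows. For the special vertices take $\tilde P\times[0,1]$. All attachments to it are made in $\tilde P\times1$, away from $\tilde L=\tilde L\times 1$. For each other vertex take a 4-ball. Call these components the *vertex blocks*.

For each edge of $C$ attach a 1-handle $[-1,1]\times B^3$. For each square attach a 2-handle $[-1,1]^2\times D^2$. Each side of the square runs once along the corresponding 1-handle, as a product, and the corners run along arcs in the boundaries of the vertex blocks. The framings are arbitrary.

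There are finitely many orbits of handles, all free. General position in the quotient therefore makes the construction equivariant. Put $Q=\partial W\setminus(\tilde P\times0)$.

*Step 3: $Q$ is a model for both trees.* Let $e$ be an edge of $T_1$. Let $\Delta_e$ be the union of the middle slices of the handles over $e$. These are $0\times B^3$ in the 1-handles and $0\times[-1,1]\times D^2$ in the 2-handles. They are 3-balls joined by 3-dimensional 1-handles in the pattern of the fibre of $C$ over the midpoint of $e$. That fibre is a finite tree, so $\Delta_e$ is a properly embedded 3-ball. These balls are disjoint. Put $S^1_e=\partial\Delta_e\subset Q$.

Cut $W$ along all the $\Delta_e$. There is one piece $W_v$ for each vertex $v$ of $T_1$. It consists of the blocks and 1-handles of the fibre tree $C_v$, together with a 4-ball $[0,1]\times\Delta_e$, attached along a 3-ball, for each edge $e$ at $v$.

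If $v$ is free, then $C_v$ is finite and has no special vertex, so $W_v$ is a 4-ball.

If $v$ is not free, then $C_v$ has exactly one special vertex, and its quotient by the stabilizer of $v$ is a finite tree. Modulo the stabilizer, $W_v$ is therefore obtained from the special block by successively attaching finitely many 4-balls, each along a 3-ball missing $L$. Such an attachment leaves the boundary unchanged, up to a diffeomorphism that is the identity near $L$.

The boundary of $W_v$, omitting $\tilde P\times0$, is exactly the capped region of $Q$ at $v$. Thus $Q$ with the spheres $S^1_e$ is a model for $T_1$. Symmetrically, it has spheres $S^2_e$ making it a model for $T_2$, with the same copy of $\tilde L$.

*Step 4: the arcs.* The part of $Q$ in a vertex block is connected, being the complement of a neighbourhood of a graph in a connected 3-manifold. It misses all the spheres. The part of $Q$ in a 1-handle contains an arc $[-1,1]\times\{\mathrm{pt}\}$. This arc crosses the sphere of the corresponding tree edge once, and meets no other sphere of either family.

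Each path $\beta^i_e$ can therefore be followed by an arc in $Q$ that crosses spheres exactly as the path crosses edges. At special vertices, give it the same endpoints on $\tilde L$ as $\alpha^i_e$. At the other end vertices, use one common point for each free vertex of $T_i$. By general position, these arcs form a system of dual arcs for the $i$-th model structure on $Q$.

Lemma 2 gives diffeomorphisms $j_i:Q_i\to Q$ matching the spheres and carrying the $\alpha^i_e$ onto these arcs. Take $J=j_1^{-1}j_2$. ∎

In particular, every model is equivariantly diffeomorphic to $\tilde M$.

## 4. Realizing a pair of tree maps

A *$\Phi$-map* of a Grushko tree $T$ is a map $g:V(T)\to V(T)$ with $g(av)=\Phi(a)g(v)$. Its matrix $m(g)$ is indexed by edge orbits. For $e=[v,w]$, the entry $m(g)_{ee'}$ counts the edges of $[gv,gw]$ in the orbit of $e'$. Write $\rho(g)=\rho(m(g))$. Note that $m(g^n)\le m(g)^n$ entrywise.

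**Theorem 5.** *Let $g$ be a $\Phi$-map and $g'$ a $\Phi^{-1}$-map of the same Grushko tree $T$. Suppose that $k:P\to P$ has complexity at most $c$, where $c\geq0$. Then $f$ has complexity at most*
$$\max\bigl(c,\ \log\rho(g),\ \log\rho(g')\bigr).$$

*Proof.* Isotope $k$ to be admissible for a flow on $P$, with $c(k)\le c$. Equation (1) persists. Let $A_P,R_P$ be the two spines of this flow. Take $L=k(A_P)\cup R_P$, which is a disjoint union by admissibility.

*Step 1: a flow on $M$.* Add to $P$ one copy of $S^3$ with the north–south flow for each orbit of free vertices. Use a self-indexing function. For each end of each edge of $T/\pi$, choose a small flow box about the level $3/2$ in the corresponding component. Choose the boxes on disjoint sets of orbits, all running from a source to a sink, and away from $L\cup k^{-1}(L)$.

Remove a ball from each box, and replace the flow in the box by the rotationally symmetric flow past a sphere. This flow is tangent to the new boundary and north–south on it. Its only rest points are the two poles. Glue the boundary spheres in pairs, matching these flows. We obtain the quotient of a model $Q$ for $T$, and we identify $Q$ with $\tilde M$.

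Let $S=\bigcup S_e$ be the resulting complete sphere system in $M$. Each $S_e$ contains two new critical points, $p_e$ of index 1 and $q_e$ of index 2. (On a collar $S^2\times(-1,1)$ the function is modelled on $z(1+t^2)$, where $z$ is height on $S^2$.) We have
$$W^s(p_e)=S_e\setminus\{q_e\},\qquad W^u(q_e)=S_e\setminus\{p_e\}.$$
The closure $a_e$ of $W^u(p_e)$ is an arc ending at sinks. The closure $r_e$ of $W^s(q_e)$ is an arc ending at sources. Both families lift to systems of dual arcs. The stable and unstable manifolds of the old saddles are unchanged. So this is a flow in the sense of §2.

*Step 2: a diffeomorphism.* Let $Q_1=Q$, with the lifts of the $r_e$ as dual arcs.

Let $Q_2$ be $Q$ with the action $a*x=\Phi^{-1}(a)x$ and the orientation multiplied by $\varepsilon$. Identify its non-free part with $\tilde P$ by $\tilde k$. By (1), it is a model for $T$ with the twisted action. Use the lifts of the $a_e$ as its dual arcs.

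Apply Proposition 4 with $g_1=g'$ and $g_2=g$. The map $J$ descends to a diffeomorphism $F$ of $M$, of degree $\varepsilon$, inducing $\Phi$. It satisfies
$$F|_{A_P}=k|_{A_P},\qquad F^{-1}|_{R_P}=k^{-1}|_{R_P},\tag{2}$$
$$\#(F(a_e)\cap S_{e'})=m(g)_{ee'},\qquad \#(F^{-1}(r_e)\cap S_{e'})=m(g')_{ee'},\tag{3}$$
and the intersections in (3) are transverse.

*Step 3: the isotopy class.* An orientation-preserving diffeomorphism inducing the trivial outer automorphism of $\pi$ is isotopic to a product of twists about spheres. This is [HW, §§1–2], applied to $M$ minus a ball. So $fF^{-1}$ is such a product.

Only twists about the $S_e$ are needed. To see this, recall that sphere twists have order at most two, and that the product of the twists about the boundary spheres of a punctured 3-sphere is trivial. Surgery along an innermost disc in $S$ thus writes a twist as a product of two twists about spheres meeting $S$ in fewer circles. A sphere disjoint from $S$ bounds a punctured 3-sphere together with copies of some $S_e$, because $S$ is complete.

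Hence $f$ is isotopic to $\tau F$, where $\tau$ is a product of twists in thin collars of the $S_e$. Take these twists to rotate about the polar axis. Then $\tau$ preserves each $S_e$ and fixes $L$ and the arcs $r_e$ pointwise. So $\tau F$ still satisfies (2) and (3). Rename it $F$.

*Step 4: the matrices.* By (2), both $F(A_P)$ and $F^{-1}(R_P)$ miss $S$. This disjointness, the transverse counts for $k$, and the counts in (3) persist under small perturbations. After perturbing $F$ to be admissible, and listing the old critical points first, we get
$$G_1(F)=\begin{pmatrix}G_1(k)&0\\ *&m(g)\end{pmatrix},\qquad G_2(F)=\begin{pmatrix}G_2(k)&0\\ *&m(g')\end{pmatrix}.$$
The bound follows. ∎

## 5. Choosing the tree maps

**Lemma 6.** *Some Grushko tree has a $\Phi$-map $g$ with $\rho(g)\le e^{\gamma_+(f)}$.*

*Proof.* Take a relative train track representative of $\Phi$. These exist by [BH] for free groups and by [CT, Ly] for free products. The matrix is block triangular. Each diagonal block is zero, a permutation matrix, or irreducible with eigenvalue $\lambda_r>1$.

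In the last case, the tightened iterates of an edge of that stratum are $r$-legal: no edge of the stratum cancels under further iteration. A long iterate crosses two edges of the stratum in the same oriented orbit. The element $a\in\pi$ taking one to the other has an $r$-legal axis. The translation length of $\Phi^n(a)$ is therefore at least a constant times $\lambda_r^n$. Translation length is at most a constant times word length, so $\log\lambda_r\le\gamma_+(f)$. ∎

**Lemma 7.** *Every Grushko tree has $\Phi^{-n}$-maps $g'_n$ with $\rho(g_n')\le e^{n\gamma_-(f)+o(n)}$.*

*Proof.* Let $\ell_n=\max_s|\Phi^{-n}(s)|$. Fix a vertex $o$ and representatives of the vertex orbits. Send each free representative to $o$. Send a non-free representative $v$ to the vertex fixed by $\Phi^{-n}(\operatorname{Stab}v)$, and extend equivariantly.

For a fixed $a\ne1$ in $\operatorname{Stab}v$, the image of $v$ is the midpoint of $[o,\Phi^{-n}(a)o]$. It thus lies within $O(\ell_n)$ of $o$. Each edge orbit contains an edge $[v,bw]$ with $v,w$ representatives and $b$ in a fixed finite subset of $\pi$. So all entries of $m(g'_n)$ are $O(\ell_n)$. ∎

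**Lemma 8.** *If $T$ has a $\Phi$-map $g$ with $\rho(g)\le1$, then it has a $\Phi^{-1}$-map $g'$ with $\rho(g')\le1$.*

*Proof.* We prove a statement about invariant subforests $Y\subset T$. Suppose that a $\Phi$-map $g:V(Y)\to V(Y)$ induces a bijection on the set of components, and that $\rho(g)\le1$. We show that some $\Phi^{-1}$-map $g'$ induces the inverse bijection and has $\rho(g')\le1$. Induct on the number of edge orbits. If there are none, take $g'=g^{-1}$.

Suppose that $Y$ has a vertex of valence one. Let $r:Y\to Y_1$ collapse the orbit of its edge. The matrix of $rg|_{V(Y_1)}$ is a principal submatrix of $m(g)$. Induction gives a map $g_1'$ on $Y_1$, and $g'=g_1'r$ works.

Otherwise each component $K$ is minimal under its stabilizer. Indeed, the action is cocompact, and a vertex farthest from a proper invariant subtree would have valence one. The geodesics $[gv,gw]$ coming from the component mapped into $K$ form an invariant subtree, so they cover $K$. Hence $m(g)$ has no zero column.

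Choose a strongly connected component $H$ of the directed graph of $m(g)$ that receives no arrow from outside. Its block is nonzero, irreducible and integral, with spectral radius at most one. It is therefore a permutation matrix.

Remove the open edges of $H$ from $Y$ to get $Y_0$. Collapse each component of $Y_0$ in $Y$ to get a forest $\bar Y$. Then $g$ induces a simplicial map $\bar g$ of $\bar Y$ that is bijective on edges and on components. A map of trees taking edges injectively to edges is injective, so $\bar g$ is an isomorphism. In particular, $g$ induces a bijection on the components of $Y_0$.

Induction gives $g'$ on $V(Y_0)=V(Y)$, inducing $\bar g^{-1}$ on the vertices of $\bar Y$. On $Y$, its matrix is block triangular. The diagonal blocks are its matrix on $Y_0$ and a permutation matrix. ∎

## 6. Irreducible manifolds

Call a real number $\theta$ *allowable* for $f$ if
$$\theta\ge\max(\gamma_+(f),\gamma_-(f))\quad\text{and}\quad\theta>\min(\gamma_+(f),\gamma_-(f)).$$

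**Proposition 9.** *Let $M$ be irreducible.*

*(a) If $\gamma_+(f)=0$, then $f$ has complexity $0$.*

*(b) If $\theta$ is allowable, then $f^n$ has complexity at most $n\theta$ for all large $n$.*

We need three lemmas.

**Lemma 10.** *Suppose that $f$ preserves a smooth function $u$ and has finite order on an invariant neighbourhood $U$ of its critical set. Then $f$ preserves a Morse function, and $f$ has complexity $0$.*

*Proof.* For a finite group action, invariant Morse functions are dense among invariant functions [Was]. Choose one, $v$, close to $u$ on $U$. Let $\chi$ be an invariant cutoff supported in $U$ and equal to 1 near the critical set. Then $u+\chi(v-u)$ is invariant and Morse. Rename it $u$, and choose a Morse–Smale gradient flow for it.

Let $p,q$ be critical points of equal index. On the closure of $f(W^u(p))$ we have $u\le u(p)$, with equality only at $f(p)$. On the closure of $W^s(q)$ we have $u\ge u(q)$, with equality only at $q$.

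So if $u(q)\ge u(p)$, the closures are disjoint unless $q=f(p)$. In that case they meet only at $q$. They are transverse there, because the Hessian is negative definite on one tangent space and positive definite on the other. These facts survive a small admissible perturbation. Ordered by critical value, $G_1$ and $G_2$ are then block triangular, with permutation matrices on the diagonal. ∎

**Lemma 11.** *Given a metric on $M$, there is a constant $K$ such that every diffeomorphism $F$ has complexity at most $K+\log\max(\|DF\|,\|DF^{-1}\|)$.*

*Proof.* Fix a Morse–Smale gradient flow that is standard in Morse charts. Its stable and unstable manifolds have finite volume [HL]. Choose diffeomorphisms $\sigma_s$ near the identity, with $s$ in a small closed ball, such that $s\mapsto\sigma_s^{\pm1}(x)$ is a submersion for every $x$. For a curve $\alpha$ and a surface $V$, the coarea formula gives
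$$\int\#(\sigma_s^{\pm1}(\alpha)\cap V)\,ds\le \mathrm{const}\cdot\operatorname{length}(\alpha)\operatorname{area}(V).$$

The map $\sigma_sF\sigma_t$ is admissible for almost every $(s,t)$. Integrate the entries of $G_1$ first in $s$, and those of $G_2$ first in $t$. The mean of the sum of all entries is at most a constant times $\max(\|DF\|,\|DF^{-1}\|)$. Choose admissible parameters where the sum is at most its mean. ∎

**Lemma 12 (standard form).** *If $M$ is irreducible, then after an isotopy one of the following holds.*

*(I) $f$ has finite order.*

*(II) $M=T^3$, and $f$ is linear with irreducible characteristic polynomial.*

*(III) A possibly empty family of tori cuts $M$ into pieces of three types, permuted by $f$.*

- *Hyperbolic pieces, on which $f$ has finite order.*
- *Collars $T^2\times[-1,1]$, on which $f(x,t)=(Bx+b(t),\pm t)$, with $f$ of finite order near $t=0$.*
- *Seifert pieces, on which $f$ maps fibres isometrically to fibres and covers a map $\psi$ of the Euclidean or hyperbolic base orbifolds.*

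*The bases are in turn cut into pieces where $\psi$ has finite order, smoothed pseudo-Anosov or Anosov pieces, and annuli. On the annuli $\psi(x,t)=(\pm x+b(t),\pm t)$, with $\psi$ of finite order near $t=0$. All maps are products near the cuts.*

*In case (III), let $\lambda$ be the largest dilatation, or $1$ if there is none. Then $\log\lambda\le\min(\gamma_+(f),\gamma_-(f))$. For any $\eta>0$, the representative can be chosen so that*
$$\|Df^{\pm n}\|=O\bigl(n^2\lambda^{(1+\eta)n}\bigr).\tag{4}$$

*Proof.* We first recall the classical isotopy results.

- On spherical and hyperbolic manifolds, $f$ is isotopic to an isometry [Mc, GMT]. Every component of a compact Lie group contains an element of finite order, so we get (I).
- Sol manifolds have finite mapping class groups [Ko], and these are realized by finite group actions [Z]. This gives (I).
- On flat manifolds, $f$ is isotopic to an affine map, by Bieberbach's theorem and [Wal]. If $b_1=0$, it has finite order. If $b_1=1$, it preserves the Seifert fibration tangent to the parallel vector field. On $T^3$, either (II) holds or a rational eigenvector gives an invariant circle fibration.
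- The remaining closed Seifert manifolds have a unique fibration up to isotopy [Wal, Sc, BO].
- Otherwise, make $f$ preserve collars of the JSJ tori. It can then be made isometric on the hyperbolic pieces and fibre-preserving on the Seifert pieces, by Mostow–Prasad rigidity and [Wal].

*The bases.* Put $\psi$ in Nielsen–Thurston form, with the cone points marked [FLP, JWW], and lift the isotopy.

We smooth the pseudo-Anosov pieces by Katok's slow-down [Ka]. Near a singular point, marked point or puncture, $\psi$ is a flat isometry composed with the time-one map of $V=(\log\lambda')(x\partial_x-y\partial_y)$. Here $\lambda'\le\lambda$ is the dilatation of the piece. Replace $V$ by $\chi(r)V$, where $r$ is the distance to the point. Choose $0\le\chi\le1$ to vanish near $0$, to equal 1 outside a tiny neighbourhood, and to satisfy $|r\chi'|\le\eta$.

Then $\|D(\chi V)\|\le(1+\eta)\log\lambda$, and the new map is a finite-order isometry near these points. Delete round discs about the punctures, and smooth the metric symmetrically at the other points. On these pieces we now have $\|D\psi^{\pm1}\|\le\lambda^{1+\eta}$.

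*The fibres.* Parametrize regular fibres by the local circle action, with length one. Deform each fibre map $\phi$ linearly to the isometry
$$\vartheta\mapsto\pm\vartheta+\int_0^1(\phi(s)\mp s)\,ds.$$
This deformation commutes with isometries of the circle, so it is globally defined, including near exceptional fibres. A further rotation of fibres makes $f$ affine on the boundary tori.

*The collars.* Choose product coordinates matching the affine structures at the two ends. Every diffeomorphism of $T^2\times I$ fixing the boundary is isotopic, relative to the boundary, to one that translates each level [Wal]. So $f$ can be given the stated form.

The linear part of a return map has finite order. Indeed, either the collar meets a hyperbolic piece, or the linear part preserves a pair of distinct fibre slopes. Making each $b(t)$ a rational constant near $0$ gives finite order there. The annuli in the bases are treated in the same way.

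*The estimates.* Derivatives grow at most linearly on collars and annuli. On a Seifert piece, $Df$ is block triangular, with one isometric block and one block $D\psi$. This proves (4).

Finally, a power of $f$ preserves a Seifert piece and a subsurface of its base with dilatation $\lambda$. The group of the piece is undistorted in $\pi$ [KL] and surjects onto the orbifold group of the base. There, some conjugacy class grows at exponential rate $\log\lambda$ per iterate of $\psi$, and likewise for $\psi^{-1}$. (Apply [FLP] in a finite surface cover.) Hence $\gamma_\pm(f)\ge\log\lambda$. ∎

*Proof of Proposition 9.* In case (I), apply Lemma 10 to a constant function, for $f$ and for its powers.

*Case (III), part (b).* We have $\theta>\log\lambda$. Choose $\eta$ with $(1+\eta)\log\lambda<\theta$, and combine (4) with Lemma 11.

*Case (III), part (a).* Here $\lambda=1$, so there are no pseudo-Anosov or Anosov pieces. Take the function $-t^2$ on the collars and on the base annuli. Extend it invariantly over the hyperbolic pieces and the finite-order pieces of the bases.

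On the bases, $\psi$ has finite order near the critical set. The perturbation in Lemma 10, carried out equivariantly in a finite surface cover, makes the critical points there isolated. Pulling back gives an $f$-invariant function $u$ on $M$. Its critical set in the Seifert pieces consists of finitely many fibres.

In equivariant product charts about these fibres, $f$ has the form $(\vartheta,z)\mapsto(\pm\vartheta+d(z),\psi(z))$. Rotate the fibres to make $d$ vanish near the centres. This isotopy preserves $u$, and afterwards $f$ has finite order near the whole critical set. Apply Lemma 10.

*Case (II).* Let $B$ be the matrix. It has no eigenvalue of modulus one, since that would force an eigenvalue $\pm1$. So (a) is vacuous. After inverting $f$ if necessary, exactly one eigenvalue $\lambda_1$ has modulus greater than one. Since $|\det B|=1$, we have $|\lambda_1|>\rho(B^{-1})$.

Let $v$ and $w$ be right and left eigenvectors for $\lambda_1$, with $w(v)>0$. Take a rational simplicial cone around $v$ whose nonzero vectors satisfy $w>0$, and subdivide it into unimodular cones. By irreducibility, $v$ lies in no rational plane, so it is interior to one of them. In the corresponding basis of $\mathbb Z^3$, the matrices $\lambda_1^{-n}B^n$ converge to a positive matrix.

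Use the product flow in this basis, and the map $x\mapsto B^nx+b$ with $b$ generic. Up to transposition, $G_1$ and $G_2$ are the entrywise absolute values of $B^n$ and $B^{-n}$. For large $n$ we get $\rho(G_1)=|\lambda_1|^n$, while $\rho(G_2)=O(\rho(B^{-1})^n)$. The complexity is thus at most $n\log|\lambda_1|\le n\theta$. ∎

## 7. Proofs of the main theorems

**Proposition 13.** *Both parts of Proposition 9 hold for every $M$.*

*Proof.* We may assume that $M$ is not irreducible.

*The summands.* Let $r$ be the return map of $k$ on a component of $P$ of period $m$. The group of that component is a free factor of $\pi$, hence undistorted. So (1) gives $\gamma_\pm(r)\le m\gamma_\pm(f)$.

If $r$ has complexity at most $c$, then $k$ has complexity at most $c/m$ on the orbit of the component. To see this, identify the $m$ components by powers of $k$ and use the same flow on each. All steps but one become the identity, which is admissible with identity matrices. The spectral radii are then the $m$-th roots of those for $r$.

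In (a), Proposition 9 now shows that $k$ has complexity $0$.

In (b), $m\theta$ is allowable for $r$. Put $d=\gcd(m,n)$. Under $k^n$, the orbit splits into orbits of length $m/d$, with return maps conjugate to $r^{n/d}$. For large $n$, the complexity of $k^n$ on each is at most $(n/d)(m\theta)/(m/d)=n\theta$.

*Part (a).* Lemmas 6 and 8 give maps $g,g'$ of one tree with $\rho(g),\rho(g')\le1$. Apply Theorem 5.

*Part (b).* After inverting $f$ if necessary, $\theta\ge\gamma_+(f)$ and $\theta>\gamma_-(f)$. Take $T$ and $g$ from Lemma 6, so that $\rho(g^n)\le e^{n\theta}$. Lemma 7 gives maps $g'_n$ of the same tree with $\rho(g'_n)\le e^{n\theta}$ for large $n$. Apply Theorem 5 to $f^n$, $k^n$, $g^n$ and $g'_n$. ∎

*Proof of Theorem A.* Morse–Smale diffeomorphisms have zero entropy, so (1) implies (2). Bowen's inequality shows that (2) implies (3). Proposition 13(a) and Theorem 1 show that (3) implies (1). ∎

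*Proof of Theorem B.* Every homeomorphism homotopic to $f^n$ has entropy at least $n\Gamma(f)$. Every $\theta>\Gamma(f)$ is allowable, and $\theta=\Gamma(f)$ is allowable when $\gamma_+(f)\neq\gamma_-(f)$. Apply Proposition 13(b) and Theorem 1. ∎

*Proof of Theorem C.* Here $P$ is empty. Let $T$ be the universal cover of the graph. The two graph maps lift to a $\Phi$-map and a $\Phi^{-1}$-map, whose matrices are bounded entrywise by the transition matrices. Apply Theorems 5 and 1. ∎
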